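\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\La}{\Lambda}
\newcommand{\PP}{\mathsf P}
\newcommand{\ee}{\mathfrak e}
\DeclareMathOperator{\Ex}{Ex}

\title{Stationary measures of mean-zero exclusion processes\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the exclusion process on $\Z^d$ with an irreducible, translation invariant kernel of mean zero and finite variance. We prove that every stationary measure is a mixture of homogeneous Bernoulli measures. No symmetry of the kernel and no spatial invariance of the measure is assumed. We also prove that all long-time limit points, from arbitrary initial states, are such mixtures, and that the process started from any configuration of asymptotic density $\alpha$ converges to the Bernoulli measure of density $\alpha$. The proof treats the state as a local perturbation of equilibrium and removes the discrepancies of the basic coupling by a De Giorgi iteration.
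\end{abstract}

\section{Introduction}

Let $d\ge1$ and let $p:\Z^d\to[0,\infty)$ satisfy $p(0)=0$ and
\begin{equation}\tag{A}
\operatorname{supp}p\text{ generates the group }\Z^d,\qquad
\sum_z|z|^2p(z)<\infty,\qquad \sum_z z\,p(z)=0 .
\end{equation}
The exclusion process $\eta(t)$ on $X=\{0,1\}^{\Z^d}$ has semigroup $S(t)$ and generator
\[
\Omega=\sum_{y,z}p(z-y)\,\Omega_{yz},\qquad
\Omega_{yz}f=\eta_y(1-\eta_z)\nabla_{yz}f,\qquad
\nabla_{yz}f(\eta)=f(\eta^{yz})-f(\eta),
\]
where $\eta^{yz}$ is $\eta$ with the values at $y$ and $z$ exchanged. The Bernoulli product measures $\nu_\alpha$, $0\le\alpha\le1$, are stationary. Kernels with a drift can have other extremal stationary measures. The problem we solve is whether this can happen without a drift.

\paragraph{Previous results.}
The $\nu_\alpha$ are known to be the only extremal stationary measures for symmetric kernels on $\Z^d$ (Liggett and Spitzer, by duality; see \cite[Ch.~VIII]{IPS}), and for mean-zero kernels on $\Z$ (Liggett \cite{L76}, assuming only a first moment).

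For non-symmetric kernels in $d\ge2$, the known results restrict the measure. Liggett \cite{L76} classified the translation invariant stationary measures. Bramson and Liggett \cite{BL} classified the stationary product measures. They also treated measures invariant under translations orthogonal to a vector $v$, and showed that these give nothing new when $v$ is orthogonal to the drift. They suspected that every extremal stationary measure has such a partial invariance, but wrote that they were ``quite far from being able to prove this''. Amir, Bahadoran, Busani and Saada \cite{ABBS} obtained classifications on $\Z\times\{\text{finite set}\}$, and record that the problem in several dimensions is open.

Two general methods come close. The entropy method of Holley and Stroock \cite{HS} bounds the entropy production of a stationary measure in a box of side $M$ by $O(M^{d-2})$, which can be decisive only for $d\le2$. The hydrodynamic limit for finite range mean-zero kernels, due to Xu \cite{Xu}, controls spatial averages but not the law near a given site. Convergence at a given site for asymmetric attractive systems has been proved from product initial measures by Landim \cite{La}, and from deterministic configurations in $d=1$ with nonzero drift by Bahadoran and Mountford \cite{BM}.

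\paragraph{New results.} Assume (A) throughout.

\begin{theorem}\label{t1}
\emph{(a)} The stationary measures are exactly the mixtures of the $\nu_\alpha$. The extremal ones are exactly the $\nu_\alpha$, $0\le\alpha\le1$.

\emph{(b)} For any probability measures $\mu_n$ on $X$ and any $t_n\to\infty$, every weak limit point of $\mu_nS(t_n)$ is a mixture of the $\nu_\alpha$.
\end{theorem}

Let $\mathcal M$ be the set of measurable $\rho:\R^d\to[0,1]$ with the weak$^*$ topology of $L^\infty$. It is compact and metrizable. For real $N\ge1$ define $\pi^N(\eta)\in\mathcal M$ by $\pi^N(\eta)(u)=\eta_{\lfloor Nu\rfloor}$.

\begin{theorem}\label{t2}
Let $N\to\infty$ along a sequence. If $\pi^N$ converges to the constant $\alpha$ in probability under $\mu_N$, then $\mu_NS(N^2)\to\nu_\alpha$. In particular, $\delta_\eta S(t)\to\nu_\alpha$ for every configuration $\eta$ such that $\pi^N(\eta)\to\alpha$.
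\end{theorem}

Theorem \ref{t1}(a) is new for non-symmetric kernels in $d\ge2$, and it confirms the suspicion of Bramson and Liggett for all kernels satisfying (A). Theorem \ref{t2} applies to every periodic configuration, and to almost every sample of any translation-ergodic measure. We do not treat kernels with infinite variance or nonzero mean.

\paragraph{Method.}
Our treatment of long jumps adapts an idea of Jung \cite{Jung}, who builds on \cite{ABL}. He compares an evolving law with a known stationary law through the basic coupling. A local perturbation of the rates acts as a source of discrepancies, the dynamics never multiplies them, and if they disperse then the perturbation has no global effect. In \cite{Jung} the discrepancies move as symmetric random walks away from the perturbation, and dispersal is a Green function bound.

For a non-symmetric kernel the discrepancies are not Markov. We prove dispersal in a different form: after a diffusive time, most of the discrepancies between the process and $\nu_k$ can be absorbed into a Bernoulli measure of slightly higher density (Lemma \ref{step}). Long jumps are treated as a perturbation of the rates and replaced by a source. Repeating this on shrinking scales, as in De Giorgi's iteration, removes every discrepancy near the origin (Proposition \ref{reg}). The iteration starts from the fact that the density becomes macroscopically flat (Section \ref{macro}).

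Apart from textbook facts we use two results without proof: the characterization of closed forms \cite{FUY} and the Nash--Moser H\"older estimate \cite{Nash,Moser}. Both are stated where they are used.

\section{Preliminaries}

We write $|x|$ for the sup norm and $\La_M=\{x\in\Z^d:|x|\le M\}$ for real $M$. A \emph{bond} $b$ is an unordered nearest-neighbour pair. Shifts are $(\tau_x\eta)_y=\eta_{x+y}$ and $\tau_xf=f\circ\tau_x$. The average of $\eta$ over $x+\{1,\dots,\ell\}^d$ is $\eta^\ell(x)$. Positive constants $c,C$ may change from line to line.

\subsection{Entropy and exchange costs}
Let $\mu_V$ be the marginal of $\mu$ on a finite set $V$. Let $H_M(\mu|k)$ be the relative entropy of $\mu_{\La_M}$ with respect to $(\nu_k)_{\La_M}$. For $y,z\in V$ put
\[
D^{yz}_V(\mu)=\sum_{\sigma\in\{0,1\}^V}\Big(\sqrt{\mu_V(\sigma^{yz})}-\sqrt{\mu_V(\sigma)}\Big)^2,
\qquad \D_M(\mu)=\sum_{b\subset\La_M}D^b_{\La_M}(\mu).
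\]
Being a squared Hellinger distance, $D_V^{yz}$ is nondecreasing in $V$. If $y_0,\dots,y_n$ are distinct sites of $V$, the transposition $(y_0y_n)$ is a product of the $(y_{i-1}y_i)$, each used at most twice. Hence
\begin{equation}\label{path}
D_V^{y_0y_n}\le4n\sum_{i=1}^nD_V^{y_{i-1}y_i}.
\end{equation}
If $h$ depends only on the sites of $V$, then Cauchy--Schwarz gives
\begin{equation}\label{ibp}
|\mu(\nabla_{yz}h)|\le\sqrt{D^{yz}_V(\mu)}\,\big(\|h\|_{L^2(\mu)}+\|h(\eta^{yz})\|_{L^2(\mu)}\big).
\end{equation}

\subsection{Discrepancies}
Define the \emph{excess} of $\mu$ over the level $k$ by
\[
\Ex_k(\mu,M)=\min\ \E\sum_{x\in\La_M}(\eta_x-\xi_x)_+,
\]
where the minimum is over couplings of $\eta\sim\mu$ and $\xi\sim\nu_k$.

Order $\La_M$ lexicographically. Let $\mathcal F_x$ be generated by the variables at the sites of $\La_M$ preceding $x$, and let $q_x=\mu(\eta_x|\mathcal F_x)$. With independent uniform variables $U_x$, put successively $\eta_x=1\{U_x\le q_x\}$ and $\xi_x=1\{U_x\le k\}$. This is Marton's coupling \cite{Ma}. By Pinsker's inequality and the chain rule it satisfies
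\begin{equation}\label{marton}
\E\sum_{x\in\La_M}|\eta_x-\xi_x|\le\big(|\La_M|\,H_M(\mu|k)\big)^{1/2}.
\end{equation}

The next bound is \emph{linear} in $\D$, which is what makes the iteration work.

\begin{lemma}\label{static}
For $k\in[0,1]$, $\delta>0$ and integers $\ell\ge1$,
\[
\Ex_k(\mu,M)\le\frac{C\ell^2}{\delta}\,\D_{M+\ell}(\mu)+\sum_{x\in\La_M}\mu\big[(\eta^\ell(x)-k+\delta)_+\big].
\]
\end{lemma}

\begin{proof}
Marton's coupling gives $\Ex_k(\mu,M)\le\sum_x\mu[(q_x-k)_+]$. Let $y\in x+\{1,\dots,\ell\}^d$ and $h=\mu(\eta_x-\eta_y|\mathcal F_x)$. Since $h$ depends on neither $\eta_x$ nor $\eta_y$, the function $h\cdot(\eta_x-\eta_y)$ changes sign when $x$ and $y$ are exchanged. By \eqref{ibp},
\[
\mu(h^2)=\mu\big(h\cdot(\eta_x-\eta_y)\big)\le\big(D^{xy}_{\La_{M+\ell}}\,\mu(h^2)\big)^{1/2},
\]
so $\mu(h^2)\le D^{xy}_{\La_{M+\ell}}$. Put $\bar q_x=\mu(\eta^\ell(x)|\mathcal F_x)$. Averaging over $y$ and using \eqref{path} along coordinate paths, we get $\sum_x\mu[(q_x-\bar q_x)^2]\le C\ell^2\D_{M+\ell}$. Finally,
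\[
(q_x-k)_+\le\frac{(q_x-\bar q_x)^2}{4\delta}+(\bar q_x-k+\delta)_+,
\]
and Jensen's inequality bounds the expectation of the last term.
\end{proof}

\subsection{Cycles}
Finite range mean-zero kernels are positive combinations of cycles \cite{Xu,V}. We use signed combinations, so that cycles of length two and three suffice.

A \emph{cycle} is a tuple $\gamma=(0,y)$ or $(0,y,z)$ of distinct sites. Its oriented edges join consecutive entries cyclically. Let $s(\gamma)$ be its diameter, and put
\[
n_\gamma=\sum_{\text{edges }(y,z)}\delta_{z-y},\qquad
\Omega_\gamma=\sum_{\text{edges }(y,z)}\Omega_{yz},\qquad
\Omega^\gamma=\sum_x\Omega_{\gamma+x}.
\]
In any configuration, a cycle has as many edges with values $(1,0)$ as with values $(0,1)$. Therefore \emph{$\Omega_\gamma h$ has zero average over the permutations of the sites of $\gamma$}, for every $h$.

\begin{lemma}\label{cyc}
For each $z\ne0$ there is a finite decomposition $\delta_z=\sum_iz_i\delta_{e_i}+\sum_\gamma c_z(\gamma)n_\gamma$, using only cycles with $s(\gamma)\le|z|$, such that $\sum_\gamma|c_z(\gamma)|s(\gamma)^2\le C|z|^2$.
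\end{lemma}

\begin{proof}
If $y$, $y'$ and $y+y'$ are nonzero, then
\[
\delta_{y+y'}=\delta_y+\delta_{y'}-n_{(0,y,y+y')}+n_{(0,y+y')}.
\]
Use this to split $z$ into its coordinate components. Then split each $\pm ne_i$ repeatedly into $\pm\lfloor n/2\rfloor e_i$ and $\pm\lceil n/2\rceil e_i$. Since $\lfloor n/2\rfloor^2+\lceil n/2\rceil^2\le\frac59n^2$ for $n\ge2$, the total cost is $O(|z|^2)$. Finish with $\delta_{-e_i}=-\delta_{e_i}+n_{(0,e_i)}$.
\end{proof}

Set $c(\gamma)=\sum_zp(z)c_z(\gamma)$. By (A),
\begin{equation}\label{decomp}
p=\sum_\gamma c(\gamma)n_\gamma,\qquad
\Omega=\sum_\gamma c(\gamma)\Omega^\gamma\ \text{ on local functions},\qquad
\sum_\gamma|c(\gamma)|s(\gamma)^2<\infty .
\end{equation}

\section{A local entropy inequality}

Construct the process from Poisson arrows $y\to z$ of rate $p(z-y)$. Using the same arrows for several initial states gives the basic coupling.

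For $r>0$ define a modified process, with semigroup $S^r(t)$, as follows. Arrows of length at most $r$ act as usual. A longer arrow $y\to z$ sets $\eta_z=1$ and leaves $\eta_y$ unchanged. Thus long jumps are replaced by creation of particles at each site at rate
\[
\beta(r)=\sum_{|z|>r}p(z)=o(r^{-2}).
\]
Checking one arrow at a time gives two properties.
\begin{itemize}
\item[(C1)] A modified process that starts above an exclusion process stays above it.
\item[(C2)] Two ordered modified processes stay ordered, and their number of discrepancies does not increase.
\end{itemize}

\begin{lemma}\label{ent}
Fix $\kappa\in(0,1/2)$. There are $\varepsilon\in(0,1)$, $R_0$ and $C$, depending only on $p$ and $\kappa$, with the following property. Let $k\in[\kappa,1-\kappa]$ and $R_0\le R\le M$. For any $\mu$, put $\mu_t=\mu S^{\varepsilon R}(t)$ and $k_t=1-(1-k)e^{-\beta(\varepsilon R)t}$. Then
\begin{equation}\label{loc}
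\sup_{t\le R^2}H_M(\mu_t|k_t)+\int_0^{R^2}\D_M(\mu_t)\,dt\le C\big(H_{2M}(\mu|k)+M^de^{-M/R}\big).
\end{equation}
For the original process, any $\mu$ and $M\ge R_0$,
\begin{equation}\label{dir}
\int_0^{M^2}\D_M(\mu S(t))\,dt\le CM^d .
\end{equation}
\end{lemma}

The proof uses weighted sums of box entropies, following Fritz \cite{Fr} and Yau \cite{Yau}.

\begin{proof}
We may assume that all finite marginals of $\mu$, and hence of $\mu_t$, are strictly positive: mix $\mu$ with a small multiple of $\nu_k$ and pass to the limit at the end. We choose $R_0$ after $\varepsilon$, and large enough that $k_t\le1-\kappa/2$ for $t\le R^2$. Until $\varepsilon$ is chosen, constants do not depend on it.

\emph{Step 1: the derivative in one box.}
Fix $t$ and an integer $n\ge0$. Write $\La=\La_n$, $\nu=\nu_{k_t}$, $H_n=H_n(\mu_t|k_t)$ and $\D_n=\D_n(\mu_t)$. Norms are in $L^2(\nu)$. Let $f_V$ be the density of $\mu_t$ with respect to $\nu$ on $V$, and let $f=f_\La$.

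The family $\nu_{k_t}$ evolves by the creation generator $\Omega_{\rm cr}$. So creation and the time dependence of $\nu$ together contribute $\nu(f\Omega_{\rm cr}\log f-\Omega_{\rm cr}f)\le0$ to $H_n'$. Since $\nu$ is stationary for the short jumps,
\[
H_n'\le\sum_{|z-y|\le\varepsilon R}p(z-y)A_{yz},\qquad
A_{yz}=\mu_t(\Omega_{yz}\log f)-\nu(\Omega_{yz}f).
\]
If $y,z\notin\La$, then $A_{yz}=0$. If $y,z\in\La$, the inequality $a\log(b/a)-(b-a)\le-(\sqrt b-\sqrt a)^2$ gives $A_{yz}\le-\frac12D^{yz}_\La$. By irreducibility and \eqref{path}, these interior pairs contribute at most $-c\D_{n-r_0}$, where $r_0$ depends only on $p$.

\emph{Step 2: boundary terms.}
Say that a set \emph{straddles} if it meets both $\La$ and $\La^c$. For a set $Q$ of two or three sites, let $g_Q=f_{\La\cup Q}$, and let $\underline g_Q$ be the minimum of $g_Q$ over the permutations of the sites of $Q$. Put
\[
D_Q=\sum_{y,z\in Q}D^{yz}_{\La\cup Q},\qquad
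\Delta_Q=\nu\big(g_Q\log(g_Q/f)\big),\qquad
E_Q=D_Q+\sqrt{D_Q\Delta_Q}.
\]
Since $f$ is the $\nu$-average of $g_Q$ over at most three variables, $g_Q\le Cf$. Also, for $y,z\in Q$,
\begin{equation}\label{three}
\big\|\sqrt{g_Q}-\sqrt{\underline g_Q}\big\|^2\le CD_Q,\qquad
\|\sqrt{g_Q}-\sqrt f\|^2\le\Delta_Q,\qquad
\|\nabla_{yz}\sqrt f\|\le\sqrt{D_Q}+2\sqrt{\Delta_Q}.
\end{equation}
Define
\[
\Theta^Q_{yz}=\nu\Big(\eta_y(1-\eta_z)\big[\underline g_Q\nabla_{yz}\log f-\nabla_{yz}f\big]\Big),
\qquad \Theta_{yz}=\Theta_{yz}^{\{y,z\}}.
\]
As $\underline g_Q$ is invariant under permutations of $Q$, the sum of $\Theta^Q_{yz}$ around a cycle with vertex set $Q$ is zero. We claim that
\begin{align}
A_{yz}&\le\Theta_{yz}+CE_{\{y,z\}},\label{b1}\\
|\Theta_{yz}|&\le C\big(D_{\{y,z\}}+\Delta_{\{y,z\}}\big),\label{b2}\\
|\Theta_{yz}-\Theta^Q_{yz}|&\le CE_Q\qquad(y,z\in Q).\label{b3}
\end{align}
To prove these, write $g=g_{\{y,z\}}$ and $\nabla=\nabla_{yz}$, and let a prime denote composition with the exchange of $y$ and $z$. Then $\underline g=g\wedge g'$. We use the elementary bounds
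\[
\sqrt f\,(\nabla\log f)_+\le2|\nabla\sqrt f|,\qquad
\sqrt{f\wedge f'}\,|\nabla\log f|\le2|\nabla\sqrt f|,
\]
\[
|(f\wedge f')\nabla\log f-\nabla f|\le2(\nabla\sqrt f)^2 .
\]
The first, with $g\le Cf$, gives $(g-\underline g)\nabla\log f\le C(\sqrt g-\sqrt{\underline g})|\nabla\sqrt f|$. With \eqref{three} this proves \eqref{b1}. Next,
\[
|\underline g-f\wedge f'|\le C\sqrt{f\wedge f'}\,\big(|\sqrt g-\sqrt f|+|\sqrt{g'}-\sqrt{f'}|\big),
\]
so the other two elementary bounds and \eqref{three} prove \eqref{b2}.

For \eqref{b3}, let $\Pi$ be conditional expectation under $\nu$ given the sites of $\La\cup\{y,z\}$. Put
\[
u=\underline g-\Pi\underline g_Q,\qquad O=\Big(\Pi\big[(\sqrt{g_Q}-\sqrt{\underline g_Q})^2\big]\Big)^{1/2}.
\]
Then $\Theta_{yz}-\Theta_{yz}^Q=\nu(\eta_y(1-\eta_z)u\nabla\log f)$. We have $u=u'\ge0$ and $u\le\Pi(g_Q-\underline g_Q)\le C\sqrt f\,O$. Hence $u\le C\sqrt{f\wedge f'}\,(O+O')$, and so $|u\nabla\log f|\le C(O+O')|\nabla\sqrt f|$. Now \eqref{three} gives \eqref{b3}.

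Let $\Theta^\partial_{yz}=\Theta_{yz}$ if $\{y,z\}$ straddles, and $\Theta^\partial_{yz}=0$ otherwise. For exterior pairs $\Theta_{yz}=0$. For interior pairs $\Delta_{\{y,z\}}=0$, so $|\Theta_{yz}|\le CD^{yz}_\La$ by \eqref{b2}. Together with \eqref{b3}, this shows that for a translate of a cycle, with vertex set $Q$,
\begin{equation}\label{curl}
\Big|\sum_{\text{edges }(y,z)}\Theta^\partial_{yz}\Big|\le CE_Q\,1\{Q\text{ straddles}\}.
\end{equation}

\emph{Step 3: summation.}
Let $Q$ have diameter $s$, and let $\sum^*_x$ denote the sum over those $x$ for which $Q+x$ straddles. With $H_j=\D_j=0$ for $j<0$,
\begin{equation}\label{shell}
{\sum_x}^*D_{Q+x}\le Cs^2(\D_{n+s}-\D_{n-s}),\qquad
{\sum_x}^*\Delta_{Q+x}\le7(H_{n+s}-H_n).
\end{equation}
For the first bound use \eqref{path} and monotonicity in $V$: coordinate paths between points of $Q+x$ lie in $\La_{n+s}\setminus\La_{n-s}$, and each bond is used at most $Cs$ times. For the second, each translate meets at most six others, so the translates split into seven families of disjoint sets. In each family the $\Delta$'s sum to at most $H_{n+s}-H_n$, by subadditivity of conditional Shannon entropy.

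Put $w_n=R^{-1}e^{-|n-M|/R}$, $\bar H=\sum_{n\ge0}w_nH_n$ and $\bar\D=\sum_{n\ge0}w_n\D_n$. If $s\le R$, then $\sum_nw_n(H_{n+s}-H_{n-s})\le C(s/R)\bar H$, and likewise for $\D$. So for $s\le\varepsilon R$, \eqref{shell} and Cauchy--Schwarz give
\begin{equation}\label{err}
\sum_nw_n{\sum_x}^*E_{Q+x}\le Cs^2\Big(\varepsilon\bar\D+R^{-1}\sqrt{\bar\D\bar H}\Big).
\end{equation}
By Lemma \ref{cyc} and (A),
\[
p\,1_{\{|z|\le\varepsilon R\}}=\sum_iv_i\delta_{e_i}+\sum_{s(\gamma)\le\varepsilon R}\tilde c(\gamma)n_\gamma,
\qquad |v|\le\frac C{\varepsilon R},\qquad \sum_\gamma|\tilde c(\gamma)|s(\gamma)^2\le C.
\]
Apply \eqref{b1} to the straddling pairs, and insert this decomposition into $\sum p(z-y)\Theta^\partial_{yz}$. The errors in \eqref{b1} are bounded by \eqref{err}. The cycle terms are bounded by \eqref{curl} and \eqref{err}. The $v$ term is bounded by \eqref{b2} and \eqref{shell}. We obtain
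\[
\bar H'\le-c\bar\D+C\varepsilon\bar\D+\frac CR\sqrt{\bar\D\bar H}+\frac C{\varepsilon R^2}(\bar\D+\bar H).
\]
This is meant in integrated form. All sums converge, because $H_n,\D_n\le C(n+1)^d$. Choosing $\varepsilon$ small and then $R_0$ large gives $\bar H'+c\bar\D\le CR^{-2}\bar H$. Moreover $H_M\le C\bar H$, $\D_M\le C\bar\D$, and $\bar H(0)\le C(H_{2M}(\mu|k)+M^de^{-M/R})$. Gronwall's lemma proves \eqref{loc}.

For \eqref{dir}, repeat the argument with $R=M$ and the fixed measure $\nu=\nu_{1/2}$. There is no creation, but there are long jumps. For any pair, $\mu_t(\Omega_{yz}\log f)\le\nu(gf'/f)\le C$, and this term vanishes unless the pair meets $\La$. So long jumps add at most $C\beta(\varepsilon M)|\La_n|$ to $H_n'$, and at most $CM^{d-2}$ to $\bar H'$. Since $\bar H(0)\le CM^d$, \eqref{dir} follows.
\end{proof}

\section{Removing the discrepancies}

Fix $\kappa$, and let $\varepsilon$ be as in Lemma \ref{ent}. Put $m=6d+1$. Write $\mu\preceq_\theta\mu'$ if $\mu(f)\le\mu'(f)+\theta$ for all increasing continuous $f:X\to[0,1]$. This relation is preserved by $S(t)$, and the errors add when it is chained.

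\begin{lemma}\label{step}
There is $\theta_*>0$, depending only on $p$ and $\kappa$, with the following property. Let $\theta\le\theta_*$, $L\ge\theta^{-6}$, $R=\theta L$ and $k\in[\kappa,1-\kappa]$. Suppose that
\[
\Ex_k(\mu,L)\le\theta^mL^d .
\]
Put $k'=k+\theta+R^2\beta(\varepsilon R)$. Then every interval $I\subset[0,R^2]$ of length $R^2/128$ contains a time $t$ for which there is a measure $\mu'$ with
\[
\mu S(t)\preceq_\theta\mu',\qquad \Ex_{k'}(\mu',L/4)\le(\theta/2)^m(L/4)^d .
\]
\end{lemma}

\begin{proof}
Since $R\ge\theta^{-5}$, for small $\theta_*$ we have $R\ge R_0$ and $k'<1$.

Take an optimal coupling of $\eta\sim\mu$ and $\xi\sim\nu_k$. Let $\xi^+$ equal $\xi$ on $\La_L$ and $1$ elsewhere. Put $n=\theta^{m-1}L^d$. Define $\zeta=\eta\vee\xi^+$ if $\sum_{x\in\La_L}(\eta_x-\xi_x)_+\le n$, and $\zeta=\xi^+$ otherwise. By Markov's inequality, $\eta\le\zeta$ with probability at least $1-\theta$.

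Run $\zeta$ and $\xi^+$ with the modified dynamics $S^{\varepsilon R}$, using the same arrows, and let $\lambda_t$ be the law of $\zeta(t)$. By (C1), $\mu S(t)\preceq_\theta\lambda_t$. By (C2), $\zeta(t)\ge\xi^+(t)$, with at most $n$ discrepancies at all times.

On $\La_L$, the configuration $\zeta$ is obtained from $\xi$ by adding at most $n$ particles. Its density with respect to $\nu_k$ is therefore at most
\[
\sum_{j\le n}\binom{|\La_L|}{j}\kappa^{-j}\le\Big(\frac{e|\La_L|}{\kappa n}\Big)^n .
\]
Thus $H_L(\lambda_0|k)\le C\theta^{m-1}\log(1/\theta)L^d$. By \eqref{loc} with $M=L/2$, some $t\in I$ satisfies
\begin{equation}\label{good}
\D_{L/2}(\lambda_t)\le C\theta^{m-3}\log(1/\theta)L^{d-2}.
\end{equation}
The law of $\xi^+$ has zero relative entropy on $\La_L$. So, again by \eqref{loc}, the law of $\xi^+(t)$ has entropy at most $CL^de^{-1/(2\theta)}$ on $\La_{L/2}$ relative to $\nu_{k_t}$.

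Let $\ell=\lceil\theta^3L\rceil$. Then $\ell\ge\theta^{-3}$, and for small $\theta_*$ we have $\ell\le L/4$ and $n/\ell^d\le\theta^{3d}\le\theta/4$. So the discrepancies raise any block average by at most $\theta/4$. Also $k'\ge k_t+\theta$. Hence, at time $t$,
\begin{align*}
\sum_{x\in\La_{L/4}}\E\big(\zeta^\ell(x)-k'+\theta/2\big)_+
&\le\sum_{x\in\La_{L/4}}\E\big((\xi^+)^\ell(x)-k_t-\theta/4\big)_+\\
&\le CL^d\big(e^{-1/(4\theta)}+e^{-\theta^2\ell^d/8}\big)\le CL^de^{-c/\theta}.
\end{align*}
The second line uses \eqref{marton} to replace $\xi^+(t)$ by a sample of $\nu_{k_t}$, and then Hoeffding's inequality. Lemma \ref{static} with $\delta=\theta/2$, together with \eqref{good}, now gives
\[
\Ex_{k'}(\lambda_t,L/4)\le C\big(\theta^{m+2}\log(1/\theta)+e^{-c/\theta}\big)L^d .
\]
For small $\theta_*$ this is at most $(\theta/2)^m(L/4)^d$. Take $\mu'=\lambda_t$.
\end{proof}

The next proposition turns a small \emph{density} of discrepancies into a bound at the origin.

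\begin{prop}\label{reg}
Fix $k\in[\kappa,1-2\kappa]$ and $0<\theta\le\min(\theta_*,\kappa/3)$. Let $L\to\infty$ along a sequence. Suppose that $\Ex_k(\mu^L,L)\le\theta^mL^d$ and $s^L\in[\theta^2L^2/2,\theta^2L^2]$. Then for every increasing local $f:X\to[0,1]$,
\[
\limsup_{L\to\infty}\ \mu^LS(s^L)(f)\le\nu_{k+3\theta}(f)+2\theta .
\]
\end{prop}

\begin{proof}
Put $\theta_j=2^{-j}\theta$, $L_j=4^{-j}L$ and $R_j=\theta_jL_j$. Let $J$ be the first index with $L_J<\theta_J^{-6}$. As $L\to\infty$ we have $J\to\infty$. Since $L_J\ge\theta_{J-1}^{-6}/4$, also $R_J\to\infty$.

Define levels $k^0=k$ and $k^{j+1}=k^j+\theta_j+R_j^2\beta(\varepsilon R_j)$. Because $R_{j+1}=R_j/8$,
\[
\sum_{j\le J}R_j^2\beta(\varepsilon R_j)\le2\varepsilon^{-2}\sum_{|z|>\varepsilon R_J}|z|^2p(z)\longrightarrow0 .
\]
So $k^{J+1}\le k+3\theta\le1-\kappa$ for large $L$.

Start from $\mu_0=\mu^L$ and $s_0=s^L$. For $j\le J$ we construct measures $\mu_j$ and remaining times $s_j\in[R_j^2/2,R_j^2]$ such that
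\[
\mu^LS(s_0-s_j)\preceq_{\theta_0+\dots+\theta_{j-1}}\mu_j,\qquad \Ex_{k^j}(\mu_j,L_j)\le\theta_j^mL_j^d .
\]
To pass from $j<J$ to $j+1$, apply Lemma \ref{step} to $\mu_j$ with
$I=\{t:s_j-t\in[R_{j+1}^2/2,R_{j+1}^2]\}$, and set $s_{j+1}=s_j-t$.

At the last stage, $\Ex_{k^J}(\mu_J,L_J)\le\theta_J^mL_J^d\le\theta_J$. So with probability at least $1-\theta_J$ there is no excess particle at all in $\La_{L_J}$. Thus $\mu_J\preceq_{\theta_J}\lambda$, where $\lambda$ is $\nu_{k^J}$ on $\La_{L_J}$ and fully occupied elsewhere. By (C1),
\[
\mu^LS(s^L)\preceq_{2\theta}\lambda S^{\varepsilon R_J}(s_J).
\]
By \eqref{loc}, the last measure has entropy at most $C\theta_J^{-6d}e^{-1/(2\theta_J)}$ on $\La_{L_J/2}$, relative to a Bernoulli measure of density at most $k^{J+1}$. This bound tends to zero while $L_J\to\infty$. Pinsker's inequality completes the proof.
\end{proof}

\section{The macroscopic density}\label{macro}

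Put $\rho^N_t=\pi^N(\eta(tN^2))$ and $\langle\rho,G\rangle=\int\rho G\,du$. We need a hydrodynamic statement in infinite volume, for arbitrary initial laws and under (A) alone. We prove it by a version of the nongradient method of Varadhan and Quastel (see \cite{KL}, and \cite{Xu} for finite range mean-zero kernels). No regularity of the diffusion matrix is needed.

\begin{prop}\label{hydro}
There is a bounded Borel function $a$ from $[0,1]$ to the symmetric $d\times d$ matrices, with $a\ge c\,\mathrm{Id}$, such that the following holds. For any sequence $N\to\infty$ and any initial laws, the processes $\rho^N$ are tight in $D([0,\infty),\mathcal M)$. Almost surely, any limit $\rho$ is continuous in time, satisfies $\nabla\rho\in L^2([0,T]\times U)$ for all $T$ and all bounded $U$, and is a weak solution of
\[
\partial_t\rho=\operatorname{div}\big(a(\rho)\nabla\rho\big).
\]
\end{prop}

\subsection{Closed forms and the matrix $a$}
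Fix $\alpha\in(0,1)$ and put $\chi=\alpha(1-\alpha)$. A \emph{closed form} is a family $\omega_b\in L^2(\nu_\alpha)$, indexed by bonds, with two properties. First, $\omega_{b+x}=\tau_x\omega_b$. Second, for every box there is a \emph{potential} $\psi\in L^2(\nu_\alpha)$ with $\omega_b=\nabla_b\psi$ for all $b$ in the box. Closed forms make up a Hilbert space with $\|\omega\|^2=\sum_i\nu_\alpha(\omega_{\{0,e_i\}}^2)$. Examples are
\[
(\mathbf dF)_b=\nabla_b\sum_x\tau_xF\quad(F\text{ local}),\qquad
\ee^i_b=\nabla_bh^i,\quad h^i=\sum_xx_i\eta_x .
\]
The sums are formal, but their gradients are local functions. Let $\mathcal E_\alpha$ be the closure of $\{\mathbf dF:F\text{ local}\}$. We use the following theorem.

\medskip\noindent\textbf{Closed forms theorem} (Funaki, Uchiyama and Yau \cite[Theorem 4.1]{FUY}; see also \cite{BS}). \emph{Every closed form lies in $\operatorname{span}\{\ee^1,\dots,\ee^d\}+\mathcal E_\alpha$.}
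\medskip

We have $\langle\ee^i,\ee^j\rangle=2\chi\delta_{ij}$. Also $\langle\ee^i,\mathbf dF\rangle=-2\sum_x\nu_\alpha((\eta_0-\eta_{e_i})\tau_xF)=0$, by telescoping. Hence every closed form satisfies
\begin{equation}\label{slope}
\omega\in\chi^{-1}\sum_iq_i\ee^i+\mathcal E_\alpha,\qquad\text{where }
q_i=\tfrac12\langle\omega,\ee^i\rangle=\nu_\alpha(\eta_0\,\omega_{\{0,e_i\}}).
\end{equation}

For closed forms $\omega,\tilde\omega$ with potentials $\psi,\tilde\psi$ in a box containing $\gamma$, define
\[
B_\gamma(\omega,\tilde\omega)=-\nu_\alpha(\psi\,\Omega_\gamma\tilde\psi),\qquad B=\sum_\gamma c(\gamma)B_\gamma .
\]
In $B_\gamma$ we may subtract from $\psi$ its average over the permutations of $\gamma$. So $B_\gamma$ does not depend on the choice of potentials. As in \eqref{path}, $\|\nabla_{yz}\psi\|_{L^2(\nu_\alpha)}\le C|y-z|\,\|\omega\|$, and therefore $|B_\gamma(\omega,\tilde\omega)|\le Cs(\gamma)^2\|\omega\|\|\tilde\omega\|$. Moreover $B_\gamma(\omega,\omega)=\frac14\sum_{\text{edges}}\nu_\alpha[(\nabla_{yz}\psi)^2]$, and each term depends only on $z-y$. By \eqref{decomp} and irreducibility,
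\[
|B(\omega,\tilde\omega)|\le C\|\omega\|\|\tilde\omega\|,\qquad
B(\omega,\omega)=\tfrac14\sum_zp(z)\,\nu_\alpha[(\nabla_{0z}\psi)^2]\ge c\|\omega\|^2 .
\]
Here each term uses a potential in a box containing $0$ and $z$. The constants do not depend on $\alpha$.

By Lax--Milgram, for each $q\in\R^d$ there is a unique $\omega^q\in\chi^{-1}\sum_iq_i\ee^i+\mathcal E_\alpha$ with $B(\omega^q,\cdot)=0$ on $\mathcal E_\alpha$. It satisfies $2|q|^2/\chi\le\|\omega^q\|^2\le C|q|^2/\chi$. Define
\[
(\tilde a(\alpha)q)_i=B(\omega^q,\ee^i).
\]
Then $|\tilde a(\alpha)q|\le C|q|$ and $q\cdot\tilde a(\alpha)q=\chi B(\omega^q,\omega^q)\ge c|q|^2$. The function $\tilde a$ is Borel, since it is the pointwise limit of its Galerkin approximations along a fixed basis of $\{\mathbf dF\}$, and these are continuous in $\alpha$. Put $\tilde a(0)=\tilde a(1)=\mathrm{Id}$, and let $a$ be the symmetric part of $\tilde a$.

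\subsection{Proof of Proposition \ref{hydro}}
Fix $T$ and $K\ge1+\sqrt T$, and let $U=(-K,K)^d$. Constants may depend on $K$ and on test functions, but not on $N$ or the initial law. Let $\mathfrak D_N(t)$ be $N^{2-d}\D_{4KN}$ evaluated at the law of $\eta(tN^2)$. By \eqref{dir},
\begin{equation}\label{energy}
\int_0^T\mathfrak D_N(t)\,dt\le C.
\end{equation}
Below, functions of the configuration are evaluated at time $tN^2$.

\emph{Step 1: a basic bound.}
Call a function \emph{slow} if it is bounded by $C$, depends only on $\La_{4KN}$, and changes by at most $C/N$ when one variable is changed. Let $Q$ be a set of two or three sites, of diameter $s$. Let the $W_x$ be slow. Let the $V_x$ be bounded by $1$, with zero average over the permutations of $Q+x$, and suppose that at most $CN^d$ of them are nonzero. If $s\le N$, suppose also that each nonzero $V_x$ depends only on $\La_{4KN}$, and that $Q+x\subset\La_{4KN}$ for these $x$. Then
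\begin{equation}\label{basic}
N^{1-d}\Big|\sum_x\E[W_xV_x]\Big|\le Cs\big(1+\sqrt{\mathfrak D_N(t)}\big).
\end{equation}
For $s>N$ this is trivial. For $s\le N$, the average of $W_xV_x$ over the permutations of $Q+x$ is $O(1/N)$. So \eqref{ibp} gives
\[
|\E[W_xV_x]|\le\frac CN+C\sum_{y,z\in Q+x}\big(D^{yz}_{\La_{4KN}}\big)^{1/2}.
\]
Summing with Cauchy--Schwarz and \eqref{path} proves \eqref{basic}.

Let $G\in C_c^\infty(U)$ and $Y=\langle\pi^N,G\rangle$. Since $|\nabla_{yz}Y|\le C|y-z|N^{-d-1}$, \eqref{basic} and \eqref{decomp} show that for slow $W$,
\begin{equation}\label{drift}
|\E[W N^2\Omega^\gamma Y]|\le Cs(\gamma)^2\big(1+\sqrt{\mathfrak D_N}\big),\qquad
|\E[W N^2\Omega Y]|\le C\big(1+\sqrt{\mathfrak D_N}\big).
\end{equation}
For a smooth function $\phi$ of finitely many such variables $Y^j$, Taylor's formula and (A) give
\begin{equation}\label{chain}
N^2\Omega\phi=\sum_j\partial_j\phi\cdot N^2\Omega Y^j+O(N^{-d}).
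\end{equation}

\emph{Step 2: tightness.}
Write $Y_t=\langle\rho^N_t,G\rangle$. From any initial configuration, \eqref{energy}, \eqref{drift} and \eqref{chain} give $\E(Y_h-Y_0)^2\le C\sqrt h$ for $h\le1$. The strong Markov property and Aldous's criterion give tightness. The jumps of $Y$ are $O(N^{-d})$, so limits are continuous. From now on assume $\rho^N\to\rho$ in law, and take all further limits along one free ultrafilter on the sequence.

\emph{Step 3: local equilibrium on average.}
Let $\PP_N$ be the measure in the variables $(t,u,\rho,\eta)$ obtained by integrating the law of $(\rho^N_t|_U,\tau_{\lfloor Nu\rfloor}\eta(tN^2))$ against $dt\,du$ on $[0,T]\times\bar U$. These measures live on a compact space. Let $\PP$ be their limit. Its marginal in $(t,u,\rho)$ is $\PP_0=dt\,du\,\mathbb P(\rho_t|_U\in\cdot)$.

Let $\mathcal G$ be the linear span of the functions
\[
g_1(t)\,g_2(u)\,\phi\big(\langle\rho,G_1\rangle,\dots,\langle\rho,G_n\rangle\big),
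\]
with $g_1,\phi$ smooth and $g_2,G_j\in C_c^\infty(U)$. It is dense in $L^2(\PP_0)$. For $g\in\mathcal G$ write $g_x=g(t,x/N,\pi^N)$. This is a slow function.

Let $\mathcal V$ be the span of the functions $\nabla_b\varphi$ with $\varphi$ local. It contains every local function with zero average over the permutations of some finite set. For $g\in\mathcal G$ and $V\in\mathcal V$ define
\[
\mathcal J_N(g,V)=N^{1-d}\int_0^T\sum_x\E[g_x\,\tau_xV]\,dt,\qquad \mathcal J=\lim\mathcal J_N .
\]
The sequence $\mathcal J_N(g,V)$ is bounded, by \eqref{basic}. Dividing by $N$ gives $\int g\nabla_b\varphi\,d\PP=0$. So under $\PP$ the conditional law of $\eta$ given $(t,u,\rho)$ is exchangeable.

If the pairs $\{y,y+z\}$ and $\{y',y'+z\}$ are disjoint, then $(\eta_y-\eta_{y+z})(\eta_{y'}-\eta_{y'+z})$ changes sign when $y$ and $y+z$ are exchanged. Expanding the square and using \eqref{ibp}, \eqref{path} and \eqref{energy}, we find for fixed $\ell$, large $N$ and $|z|\le N$ that
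\[
N^{-d}\int_0^T\sum_{x\in\La_{KN+1}}\E\big(\eta^\ell(x)-\eta^\ell(x+z)\big)^2dt\le C\big(\ell^{-d}+|z|/N\big).
\]
Average over $z\in\{1,\dots,\lfloor\delta N\rfloor\}^d$ and let $N\to\infty$. On the set where $u+[0,\delta]^d\subset U$, the squared $L^2(\PP)$ distance between $\eta^\ell(0)$ and the average of $\rho$ over $u+[0,\delta]^d$ is then at most $C(\ell^{-d}+\delta)$. Let $\delta\to0$ and $\ell\to\infty$. De Finetti's theorem gives
\begin{equation}\label{le}
\PP=\PP_0(dt,du,d\rho)\,\nu_{\rho(u)}(d\eta).
\end{equation}

\emph{Step 4: the first-order correction is a closed form.}
Exchanging the values on a bond changes $g_x$ by $O(N^{-d-1})$. So in $\mathcal J_N(g,\nabla_b\varphi)$ we may move $g_x$ inside the gradient, with total error $O(N^{-d})$. Then \eqref{ibp}, Cauchy--Schwarz, \eqref{energy} and \eqref{le} give, for finite sums,
\[
\Big|\sum_j\mathcal J(g^j,\nabla_b\varphi^j)\Big|\le C\Big\|\sum_jg^j\varphi^j\Big\|_{L^2(\PP)} .
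\]
By the Riesz theorem there are $\omega_b\in L^2(\PP)$ with
\begin{equation}\label{riesz}
\mathcal J(g,\nabla_b\varphi)=\int g\,\varphi\,\omega_b\,d\PP .
\end{equation}
For local $F$ we have $\tau_zF-F\in\mathcal V$, and summation by parts gives
\begin{equation}\label{sbp}
\mathcal J(g,\tau_zF-F)=-\int(z\cdot\nabla_ug)\,F\,d\PP .
\end{equation}
If $F\in\mathcal V$, the right side vanishes by \eqref{le}. Thus $\mathcal J(g,\cdot)$ is shift invariant on $\mathcal V$, and $\omega_{b+z}=\tau_z\omega_b$.

We claim that for $\PP_0$-almost every $(t,u,\rho)$, the family $\omega$ is a closed form for $\alpha=\rho(u)$. Fix a box. If local functions $\varphi_b$, indexed by its bonds, satisfy $\sum_b\nabla_b\varphi_b=0$, then \eqref{riesz} gives $\sum_b\nu_\alpha(\omega_b\varphi_b)=0$ almost everywhere. Local functions form a space of countable dimension, so one null set serves for all such tuples. The operator $(\varphi_b)\mapsto\sum_b\nabla_b\varphi_b$ is a finite matrix acting on the variables in the box. Hence local tuples are dense in its kernel in $L^2(\nu_\alpha)$, and the orthogonal complement of this kernel is the range of the adjoint $\psi\mapsto(\nabla_b\psi)$. This provides a potential and proves the claim. Where $\rho(u)\in\{0,1\}$, taking $\varphi=1$ in \eqref{riesz} shows that $\omega=0$.

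Now take $F=\eta_0$ and $z=e_i$ in \eqref{sbp}, and note that $\eta_{e_i}-\eta_0=\nabla_{0e_i}\eta_0$. It follows that $\rho$ has the weak derivatives
\begin{equation}\label{grad}
\partial_i\rho(u)=\nu_{\rho(u)}(\eta_0\,\omega_{\{0,e_i\}}).
\end{equation}
In particular $\E\int_0^T\!\int_U|\nabla\rho|^2<\infty$. Since $\nabla_b$ is self-adjoint in $L^2(\nu_\alpha)$, \eqref{riesz} and the shift invariance of $\mathcal J$ also give
\begin{equation}\label{JB}
\mathcal J(g,\Omega_\gamma h^i)=-\int g\,B_\gamma(\omega,\ee^i)\,d\PP_0,\qquad
\mathcal J(g,\Omega^\gamma F)=-\int g\,B_\gamma(\omega,\mathbf dF)\,d\PP_0 .
\end{equation}

\emph{Step 5: identification of $\omega$.}
Let $F$ be local, let $g\in\mathcal G$, and put $\Phi=N^{-d-1}\sum_xg_x\tau_xF$. Both $\Phi$ and $\partial_t\Phi$ are $O(1/N)$, so Dynkin's formula gives $\int_0^T\E[N^2\Omega\Phi]\,dt\to0$. By the product rule,
\[
N^2\Omega\Phi=N^{1-d}\sum_xg_x\,\tau_x\Omega F+N^{1-d}\sum_x\tau_xF\,\Omega g_x+O(N^{-d}).
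\]
By \eqref{chain}, the middle term equals $N^{-1}\sum_jW^jN^2\Omega Y^j+o(1)$, where $W^j=N^{-d}\sum_x(\partial g_x/\partial Y^j)\,\tau_xF$ is slow. Its integrated expectation tends to zero by \eqref{drift}.

The first term contributes $\sum_\gamma c(\gamma)\mathcal J_N(g,\Omega^\gamma F)$. The number of nonzero terms in $\Omega^\gamma F$ is bounded uniformly in $\gamma$, so $|\mathcal J_N(g,\Omega^\gamma F)|\le Cs(\gamma)$ by \eqref{basic}. Dominated convergence and \eqref{JB} give $\int gB(\omega,\mathbf dF)\,d\PP_0=0$.

Thus, almost everywhere, $B(\omega,\mathbf dF)=0$ for all local $F$. By \eqref{slope} and \eqref{grad}, $\omega=\omega^q$ with $q=\nabla\rho(u)$ wherever $0<\rho(u)<1$. Therefore
\begin{equation}\label{fick}
B(\omega,\ee^i)=\big(\tilde a(\rho)\nabla\rho\big)_i .
\end{equation}
Both sides vanish where $\rho(u)\in\{0,1\}$.

\emph{Step 6: the equation.}
For fixed $\gamma$, Taylor's formula gives
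\[
N^2\Omega_{\gamma+x}Y=N^{1-d}\Big(\sum_i\partial_iG(x/N)\,\tau_x\Omega_\gamma h^i+O(1/N)\Big).
\]
The remainder has zero average over the permutations of $\gamma+x$, so it is negligible by \eqref{basic}. Apply Dynkin's formula to $\phi(Y)$, with $\phi$ smooth. Use \eqref{chain}, and sum over $\gamma$ by dominated convergence, which \eqref{drift} permits. Write now $Y_t=\langle\rho_t,G\rangle$ for the limit. By \eqref{JB} and \eqref{fick},
\begin{equation}\label{mp}
\E\phi(Y_T)-\E\phi(Y_0)=\E\int_0^T\phi'(Y_t)\,b_G(\rho_t)\,dt,\qquad
b_G(\rho)=-\int\nabla G\cdot\tilde a(\rho)\nabla\rho\,du .
\end{equation}
If $\hat a$ is a primitive of $\tilde a$, the chain rule gives $b_G(\rho)=\sum_{i,j}\int\hat a_{ij}(\rho)\,\partial_i\partial_jG\,du$. So $b_G$ is bounded, and $\tilde a$ may be replaced by its symmetric part $a$.

Identity \eqref{mp} holds for every $T$ and every sequence of initial laws. Weight the law of the process by a positive continuous function of $(\rho^N_{s_1},\dots,\rho^N_{s_n})$ with all $s_j\le s$. By the Markov property we may apply \eqref{mp} to the weighted process from time $s$ on. This shows that $\phi(Y_t)-\int_0^t\phi'(Y_r)b_G(\rho_r)\,dr$ is a martingale. Taking $\phi(y)=y$ and $\phi(y)=y^2$, we see that the continuous martingale $Y_t-\int_0^tb_G(\rho_r)\,dr$ has zero quadratic variation, so it is constant. Letting $G$ run through a countable dense family completes the proof. \qed

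\begin{cor}\label{flat}
\emph{(i)} If $\rho^N_0$ converges in probability to a constant $\alpha$, then so does $\rho^N_t$, for every $t$.

\emph{(ii)} If $N_n\to\infty$ and $t_n/N_n^2\to\infty$, then for arbitrary initial laws every limit in law of $\pi^{N_n}(\eta(t_n))$ is almost surely a constant function.
\end{cor}

\begin{proof}
(i) Let $\rho$ be a limit and $v=\rho-\alpha$. Then $v\in L^2(0,T;H^1_{\rm loc})$ and $\partial_tv\in L^2(0,T;H^{-1}_{\rm loc})$. So $v$ is continuous in $L^2_{\rm loc}$, with $v_0=0$. Testing the equation against $v\varphi^2$ gives
\[
\int v_t^2\varphi^2\le C\int_0^t\!\!\int v^2|\nabla\varphi|^2
\]
for compactly supported Lipschitz $\varphi$. As $v$ is bounded, this extends to $\varphi(u)=e^{-|u|}$. Gronwall's lemma gives $v=0$.

(ii) We use the Nash--Moser estimate \cite{Nash,Moser}. Let $A(t,u)$ be measurable and symmetric with $c\,\mathrm{Id}\le A\le C\,\mathrm{Id}$. Then a weak solution $0\le\rho\le1$ of $\partial_t\rho=\operatorname{div}(A\nabla\rho)$ on $(0,\infty)\times\R^d$, with $\nabla\rho\in L^2_{\rm loc}$, has a continuous version satisfying
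\[
|\rho_T(u)-\rho_T(u')|\le C'\big(|u-u'|/\sqrt T\big)^\sigma ,
\]
where $C'$ and $\sigma>0$ depend only on $d,c,C$.

Fix $T$, and apply Proposition \ref{hydro} to the process from time $t_n-TN_n^2$ on. Any limit of $\pi^{N_n}(\eta(t_n))$ has the law of such a $\rho_T$, so it satisfies the displayed bound almost surely. Since $T$ is arbitrary, it is constant.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $f:X\to[0,1]$ be local and increasing. We show that
\begin{equation}\label{upper}
\limsup_N\ \mu_NS(N^2)(f)\le\nu_\alpha(f).
\end{equation}
This is trivial if $\alpha=1$. Otherwise fix $k\in(\alpha,1)$. Choose $\kappa$ with $k\in[\kappa,1-2\kappa]$, and fix $0<\theta\le\min(\theta_*,\kappa/3)$. Put $L=N/\theta$, $\delta=(k-\alpha)/2$ and $\ell=\lceil\lambda N\rceil$, where $\lambda\in(0,1)$ will be chosen. By Lemma \ref{static},
\[
\Ex_k(\mu_NS(t),L)\le\frac{C\ell^2}\delta\,\D_{3L}(\mu_NS(t))+\sum_{x\in\La_L}\mu_NS(t)\big[(\eta^\ell(x)-\alpha-\delta)_+\big].
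\]
Average the right side over $t\in[0,N^2/2]$. By \eqref{dir}, the first term contributes at most $C\lambda^2\delta^{-1}L^d$. By Corollary \ref{flat}(i), the second contributes $o(L^d)$ for fixed $\lambda$. Choose $\lambda$ with $C\lambda^2\delta^{-1}<\theta^m/2$. For large $N$ there is then $t_N\le N^2/2$ with $\Ex_k(\mu_NS(t_N),L)\le\theta^mL^d$.

The remaining time $N^2-t_N$ lies in $[\theta^2L^2/2,\theta^2L^2]$. So Proposition \ref{reg} gives
\[
\limsup_N\ \mu_NS(N^2)(f)\le\nu_{k+3\theta}(f)+2\theta .
\]
Letting $\theta\downarrow0$ and then $k\downarrow\alpha$ proves \eqref{upper}.

The holes $1-\eta(t)$ form an exclusion process with kernel $p(-\cdot)$, which also satisfies (A). Applying \eqref{upper} to them gives the matching lower bound. Increasing local functions span all local functions, so $\mu_NS(N^2)\to\nu_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
(b) Suppose that $\mu_nS(t_n)\to\mu$. Put $N_n=t_n^{1/4}$, and let $\eta^{(n)}$ have law $\mu_nS(t_n-N_n^2)$. By compactness and Corollary \ref{flat}(ii), along a subsequence $\pi^{N_n}(\eta^{(n)})$ converges in law to a random constant $\alpha$. The map $\pi^{N_n}$ is a homeomorphism onto its image, so by Skorokhod's representation theorem we may assume that the convergence is almost sure. Theorem \ref{t2}, applied to each realization, gives $\delta_{\eta^{(n)}}S(N_n^2)\to\nu_\alpha$ almost surely. Taking expectations yields $\mu=\E\,\nu_\alpha$.

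(a) If $\mu$ is stationary, apply (b) with $\mu_n=\mu$. Conversely, every mixture of the $\nu_\alpha$ is stationary. By the law of large numbers a mixture determines its mixing measure, so the extreme points are exactly the $\nu_\alpha$.
\end{proof}

\end{document}
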